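\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\zf}{\zeta\left(\frac12+it\right)}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\bk}{\mathbf k}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{lemA}{Lemma $\alpha$}
\newtheorem*{lemB}{Lemma $\beta$}
\newtheorem*{lemC}{Lemma $\gamma$}
\newtheorem*{lemCa}{Lemma $\gamma_1$}
\newtheorem*{lemCb}{Lemma $\gamma_2$}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Simple zeros in short intervals]{Simple zeros of the function $\zeta(\frac12+it)$\\ in intervals of length $T^{3/10+\epsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

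\begin{abstract}
For every $\theta>3/10$, a positive proportion of the zeros of the zeta-function with ordinates in $[T,T+T^\theta]$ are simple and lie on the critical line. For zeros of odd order Moser had the exponent $5/12$ and Karatsuba $27/82$; for simple zeros the best exponent was $0.5501\ldots$. The proof iterates decoupling on the space of affine lattices. It also gives $\zeta(\frac12+it)\ll t^{3/20+\epsilon}$.
\end{abstract}

\maketitle

\section{Introduction}

Denote by $N_0(T)$ the number of zeros of odd order of $\zf$, $0<t\le T$, and by $N_0^s(T)$ the number of simple ones. The subject begins with the estimate of Hardy and Littlewood \cite{HL}
\begin{equation}\label{1.1}
N_0(T+H)-N_0(T)\gg H,\qquad H=T^{1/2+\epsilon}.
\end{equation}
Moser \cite{Mo} obtained it for $H=T^{5/12}\psi(T)\log^3T$, where $\psi$ tends to infinity arbitrarily slowly.

Below we count disjoint short segments that contain simple zeros, and deduce that
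\begin{equation}\label{1.2}
N_0^s(T+H)-N_0^s(T)\gg H\log T,\qquad T^{3/10+\epsilon}\le H\le T.
\end{equation}
This is the true order of magnitude, since the whole critical strip has $O(H\log T)$ zeros at these heights.

For $N_0$ the order $H\log T$ was reached by Selberg \cite{Se} with $H=T^{1/2+\epsilon}$, and by Karatsuba \cite{Ka} with $H=T^{27/82+\epsilon}$. Exponents slightly above $0.314$, taken over from lattice point estimates, have since been put forward for this and related problems by Rakhmonov, Khayrulloev and their collaborators (compare \cite{RKA}). For $N_0^s$, Steuding \cite{St} needed $H\ge T^{0.552}$. B.~Wang \cite{BWa} lowered this exponent to $0.5501\ldots$, using the method of \cite{AF,La}.

\begin{rem}\leavevmode
\begin{itemize}
\item[(a)] Our mean value estimate is new even without a mollifier. Bourgain and Watt \cite{BW} had the exponent $1273/4053=0.3140\ldots$ for the mean square of $\zf$ in short intervals. For the circle problem, recent work \cite{CGZZ,XWa} reaches $0.3117\ldots$. We use none of these results.
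\item[(b)] Comparing one exponential sum with a mean value over a family is the idea of Bombieri and Iwaniec \cite{BI}. Decoupling was brought into their method in \cite{Bo,BW}. For theta sums as functions on the space of affine lattices see Marklof \cite{Ma}. Our weighted decoupling is modelled on the refined decoupling of \cite{GIOW}, and Wirtinger inequalities were applied to Hardy's function by Hall \cite{Ha}. Two things appear to be new: the repetition of the decoupling step through the invariance of Haar measure, and the test for simple zeros in Lemma~$\alpha$.
\item[(c)] One expects \eqref{1.2} for all $H\ge T^\epsilon$. We do not prove this. Our method stops where the factor $d^{10}/N$ in Lemma~$\gamma_1$ reaches $1$.
\end{itemize}
\end{rem}

\section{Theorem}

Let $Z(t)=e^{i\vt(t)}\zf$ be Hardy's function, so that $\vt'(t)=\frac12\log\frac t{2\pi}+O(1/t)$. Put
\[
P=\sqrt{\frac T{2\pi}},\qquad L=\log P,\qquad e(x)=e^{2\pi ix},\qquad \widehat F(\xi)=\int F(u)e^{-i\xi u}du .
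\]

\begin{defn}
A segment of length $\pi/(2L)$ is \emph{good} if it contains a simple zero of $Z$. By $G(T,H)$ we denote the largest number of disjoint good segments in $[T,T+H]$.
\end{defn}

These segments have the same length as those of \cite{Mo}, but we do not tie their endpoints to a grid.

\begin{thm}
For every $\theta>3/10$ there are $c(\theta)>0$ and $T_0(\theta)$ such that
\begin{equation}\label{2.1}
G(T,H)>c(\theta)H\log T,\qquad T\ge T_0(\theta),\quad T^\theta\le H\le T.
\end{equation}
\end{thm}

Estimate \eqref{1.2} is immediate from \eqref{2.1}. The proof also gives the following statement, whose second part improves Bourgain's exponent $13/84$ \cite{Bo}.

\begin{cor}
For $\theta>3/10$, $T^\theta\le H\le T$ and $\epsilon>0$,
\[
\int_T^{T+H}|Z(t)|^2dt\ll H\log T,\qquad \zeta\left(\tfrac12+iT\right)\ll T^{3/20+\epsilon}.
\]
\end{cor}

\section{Main lemmas and proof of Theorem}

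\subsection{}
Put
\[
\Phi(\xi)=-\cos4\xi-\frac\pi2\,\xi^2\left(\xi^2-\frac7{10}\right)^2,\qquad \Phi^-=\max(-\Phi,0).
\]

\begin{lemA}
If a real function $F\in C_c^\infty(\R)$ has no simple zero, then
\begin{equation}\label{3.1}
\int_\R\Phi(\xi)|\widehat F(\xi)|^2d\xi\le0 .
\end{equation}
Moreover, $\Phi\ge0$ on $[0.7,1]$, and
\begin{equation}\label{3.2}
\int_{0.7}^1\Phi>0.2643,\qquad \int_0^1\Phi^-<0.2633 .
\end{equation}
\end{lemA}

Longer intervals can be cut into shorter ones, so we suppose that $3/10<\theta<1/3$ and $H=T^\theta$. Fix a smooth probability density $\varpi$ supported in $[\frac14,\frac34]$, and write $\langle F\rangle=\int F(T+Hx)\varpi(x)\,dx$. Fix a real $\varrho\in C_c^\infty((-1,1))$ with $\int_0^1\varrho'^2=\frac12$. For $\nu>0$ and smooth $V$ put
\[
B(t)=\sqrt\nu\sum_{a\ge1}\frac{\mu(a)}{a^{1/2+it}}\,\varrho\Big(\frac{\log a}{\nu L}\Big),\qquad
D_V(t)=\sum_{n\ge1}\frac1{n^{1/2+it}}\,V\Big(\frac{\log n}L\Big).
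\]
A set of smooth functions is called \emph{bounded} if the derivatives of each order are uniformly bounded on it.

\begin{lemB}
There is $\nu_0(\theta)>0$ with the following property. Let $\mathcal V$ be a bounded set of smooth functions supported in $[-1,1.01]$, let $0<\nu\le\nu_0$, and let $T$ be large in terms of $\nu$ and $\mathcal V$. Then, for $V_1,V_2\in\mathcal V$,
\begin{equation}\label{3.3}
2\big\langle|B|^2D_{V_1}\overline{D_{V_2}}\big\rangle=\int_0^\infty V_1\overline{V_2}+O_{\mathcal V}(\nu).
\end{equation}
If $V\in\mathcal V$ vanishes on $[\theta-\nu,\infty)$, then $\langle|BD_V|^4\rangle\ll_{\nu,\mathcal V}1$.
\end{lemB}

Lemma $\beta$ rests on the following estimate.

\begin{lemC}
For every $\theta>3/10$ there is $\eta>0$ with the following property. Let $\tau\ge2$, $1\le M\le\tau^{0.51}$, $Y\ge\tau^\theta$, and $\alpha,\beta\in q^{-1}\Z$ with an integer $1\le q\le\tau^\eta$. Let $\Psi(x,y)$ lie in a bounded set of smooth functions supported in $|x|\le1$, $1\le|y|\le4$. Then
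\[
\Sigma=\sum_{m,n\ge1}\frac{e(\alpha m-\beta n)}{\sqrt{mn}}\,e\Big(\tau\log\frac mn\Big)\Psi\Big(\log\frac mM,\,Y\log\frac mn\Big)\ll\tau^{-\eta}.
\]
\end{lemC}

\subsection{}
We deduce the Theorem from Lemmas $\alpha$ and $\beta$. We shall choose, in this order, a small $\kappa<\min(0.01,\frac12(\theta-0.3))$, a large $A$, and a small $\nu\le\min(\nu_0,\kappa)$.

For $2\pi xy=t$ and $x,y\ge1$, the approximate functional equation \cite[Theorem 4.13]{Ti} reads
\[
Z(t)=e^{i\vt(t)}\sum_{n\le x}n^{-1/2-it}+e^{-i\vt(t)}\sum_{n\le y}n^{-1/2+it}+O(x^{-1/2}\log t+y^{-1/2}).
\]
Let $|t-T|\le H$ and $x=P^{1+v}$ with $|v|\le\kappa$. Replacing $y$ by $P^{1-v}$ changes $O(1)$ terms. Averaging over $v$ with a smooth even density gives
\begin{equation}\label{3.4}
Z(t)=2\re\big(e^{i\vt(t)}D_V(t)\big)+O(T^{-1/5}),
\end{equation}
where $0\le V\le1$, $V=1$ on $[0,1-\kappa]$ and $\supp V\subset[-1,1+\kappa]$. Write $V=V_0+V_1+V_2$ with smooth $V_j\ge0$ such that
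\[
\supp V_0\subset[1-2\kappa,1+\kappa],\quad \supp V_1\subset[0.3,1-\kappa],\quad \supp V_2\subset[-1,0.3+\kappa].
\]

For a real cut-off $U$ put $U^u(v)=U(v)e^{iu(1-v)}$. Define the following functions of $u$, which depend on $t$:
\[
f(u)=|B(t)|\,Z(t+u/L),\qquad f_U(u)=2|B(t)|\re\big(e^{i\vt(t)}D_{U^u}(t)\big).
\]
Since $\vt(t+u/L)=\vt(t)+u+O(H/T)$, we have $f-f_V\ll T^{-1/6}$ for $|u|\le A+1$. Every derivative of $f-f_V$ is $O(T)$. By interpolation,
\begin{equation}\label{3.5}
\|f-f_V\|_{C^3[-A,A]}=o(1).
\end{equation}

Fix a smooth $k$, positive on $(-1,1)$ and zero elsewhere, with $\int k^2=1$. Put $k_A(u)=A^{-1/2}k(u/A)$. For an even function $m$ with $0\le m(\xi)\ll1+\xi^6$, define a seminorm and a smoothing of $m$ by
\[
\|g\|_m^2=\frac1{2\pi}\int m\,|\widehat{k_Ag}|^2,\qquad m^A(x)=\frac1{2\pi}\int m(x+\xi/A)|\widehat k(\xi)|^2d\xi .
\]
Then $m^A(x)=\|e^{ixu}\|_m^2$. This is bounded for $|x|\le1$, and it tends to $m(x)$ at points of continuity as $A\to\infty$.

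Suppose that $U$ vanishes beyond $1-\kappa$. In $\langle|B|^2e^{2i\vt}D_{U^u}D_{U^{u'}}\rangle$ every phase has derivative at least $\kappa L$, so this mean is negligible by repeated integration by parts. Hence \eqref{3.3} gives
\[
\langle f_U(u)f_U(u')\rangle=\int_0^\infty U(v)^2\cos\big((u-u')(1-v)\big)dv+O_{A,\kappa}(\nu)
\]
for $|u|,|u'|\le A$. The same argument applies after differentiating up to four times in each of $u$ and $u'$. Therefore
\begin{equation}\label{3.6}
\langle\|f_U\|_m^2\rangle=\int_0^\infty U(v)^2m^A(1-v)\,dv+O_{A,\kappa}(\nu).
\end{equation}
For $V_0$ we use $\|\re g\|_m\le\|g\|_m$ and \eqref{3.3}, which give
\begin{equation}\label{3.7}
\langle\|f_{V_0}\|_m^2\rangle=O(\kappa)+O_{A,\kappa}(\nu).
\end{equation}

Let $m_-=\Phi^-$. Let $m_+=\Phi$ for $0.7\le|\xi|\le1$, and $m_+=0$ elsewhere. Let $\mathcal N$ be the set of $t$ for which $Z$ has no simple zero within distance $A/L$ of $t$. For $t\in\mathcal N$ the function $k_Af$ has no simple zero, so \eqref{3.1} gives $\|f\|_{m_+}\le\|f\|_{m_-}$. By \eqref{3.5}, on $\mathcal N$,
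\[
\|f_{V_2}\|_{m_+}\le\|f_{V_1+V_2}\|_{m_-}+\|f_{V_1}\|_{m_+}+\|f_{V_0}\|_{m_+}+\|f_{V_0}\|_{m_-}+o(1).
\]
We apply \eqref{3.6} and \eqref{3.7}, and let $\nu\to0$ and then $A\to\infty$. The mean square of the left side tends to $\int_{0.7}^1\Phi$. The mean squares of the four terms on the right are in the limit at most $\int_0^1\Phi^-$, $0$, $O(\kappa)$ and $O(\kappa)$. By \eqref{3.2} and Minkowski's inequality we can fix $\kappa,A,\nu$ so that, for large $T$,
\[
\langle\|f_{V_2}\|_{m_+}^2\rangle>0.2643,\qquad \langle1_{\mathcal N}\|f_{V_2}\|_{m_+}^2\rangle<0.2633 .
\]

Now $\|f_{V_2}\|_{m_+}^2\ll\int_{-A}^Af_{V_2}^2$ and $0.3+\kappa\le\theta-\nu$. So $\langle\|f_{V_2}\|_{m_+}^4\rangle\ll1$ by Lemma~$\beta$, and Cauchy's inequality gives $\langle1-1_{\mathcal N}\rangle\gg1$. Thus the points of $[T+\frac H4,T+\frac{3H}4]$ within $A/L$ of a simple zero have measure $\gg H$. Consequently a maximal family of simple zeros in $[T+1,T+H-1]$ with mutual distances greater than $\pi/L$ has $\gg HL$ members. This proves \eqref{2.1}.

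The remaining sections contain the proofs of the three lemmas and of the Corollary.

\section{Estimate of the product $F(u)F(u+4)$}

We prove Lemma $\alpha$. Put $a=\sqrt{0.7}$ and $g=F'''+a^2F'$. Let $\mathcal Z$ be the closed set on which $F=F'=F''=0$. Outside $\mathcal Z$ every zero of $F$ is exactly double. Hence $F(u)F(u+4)<0$ implies that $\mathcal Z$ meets $(u,u+4)$.

Cut each component of $\R\setminus\mathcal Z$ into two halves. Let $\mathcal G(u)$ be the integral of $g^2$ over the half containing $u$, with $\mathcal G=0$ on $\mathcal Z$. Let $r_-(u)$ and $r_+(u)$ be the distances from $u$ to $\mathcal Z$ on the left and on the right, and put $r=\min(r_-,r_+)$. For $z\in\mathcal Z$,
\[
F(u)=\int_z^u\frac{1-\cos a(u-v)}{a^2}\,g(v)\,dv .
\]
The kernel is at most $(u-v)^2/2$, so $F(u)^2\le r(u)^5\mathcal G(u)/20$.

If $F(u)F(u+4)<0$, then $r(u+4)\le4-r_+(u)$ and $r(u)\le4-r_-(u+4)$. Also
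\[
|F(u)F(u+4)|\le\tfrac1{40}\big(r(u)r(u+4)\big)^{5/2}\big(\mathcal G(u)+\mathcal G(u+4)\big).
\]
Therefore
\[
-\int F(u)F(u+4)\,du\le\frac1{40}\int\mathcal G\,r^{5/2}\big\{(4-r_+)_+^{5/2}+(4-r_-)_+^{5/2}\big\}du .
\]
On a half of length $\ell$ we have $\{r_-,r_+\}=\{r,2\ell-r\}$, and the factor multiplying $\mathcal G$ has integral
\[
\int_0^\ell r^{5/2}\big\{(4-r)_+^{5/2}+(4-2\ell+r)_+^{5/2}\big\}dr\le\int_0^4\big(y(4-y)\big)^{5/2}dy=20\pi .
\]
Here we put $y=2\ell-r\ge r$ in the second term. Thus $-\int F(u)F(u+4)\,du\le\frac\pi2\int g^2$, which is \eqref{3.1} by Plancherel's theorem.

It remains to check \eqref{3.2}. The function $\xi^2(\xi^2-0.7)^2$ has the primitive $\Pi(\xi)=\frac17\xi^7-\frac7{25}\xi^5+\frac{49}{300}\xi^3$. On $[0.413,0.9]$ we have $\frac\pi2\Pi'<0.08<-\cos4\xi$. On $[0.9,1]$ we have $\frac\pi2\Pi'<0.15<-\cos4\xi$. So $\Phi\ge0$ on $[0.413,1]$, and
\begin{align*}
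\int_0^1\Phi^-&\le\tfrac14+\tfrac\pi2\Pi(0.413)=0.26324\ldots,\\
\int_{0.7}^1\Phi&=\tfrac14(\sin2.8-\sin4)-\tfrac\pi2\big(\Pi(1)-\Pi(0.7)\big)=0.26436\ldots.
\end{align*}

\section{Decomposition of the mean value}

We deduce Lemma $\beta$ and the Corollary from Lemma $\gamma$. The mean in \eqref{3.3} equals
\[
\nu\sum_{a,b}\mu(a)\mu(b)\varrho\Big(\frac{\log a}{\nu L}\Big)\varrho\Big(\frac{\log b}{\nu L}\Big)
\sum_{a\mid m,\ b\mid n}\frac{V_1\big(\frac{\log m/a}L\big)\overline{V_2}\big(\frac{\log n/b}L\big)}{\sqrt{mn}}
\Big(\frac nm\Big)^{iT}\widehat\varpi\Big(H\log\frac mn\Big).
\]

\subsection{}
Consider the terms with $m\ne n$. Put $\tau=T/2\pi$ and fix $\theta'\in(0.3,\theta)$. Detect $a\mid m$ and $b\mid n$ by additive characters, with $q=ab\le\tau^\nu$. Use smooth partitions of unity to localize $m\asymp M$ and $|\log(m/n)|\asymp1/Y$.

The pieces with $Y<\tau^{\theta'}$ are negligible, by the decay of $\widehat\varpi$. There are $O(L^2)$ other non-empty pieces. For $\nu<0.01$, each is an average of complex conjugates of sums $\Sigma$. By Lemma~$\gamma$ with $\theta'$, the total is $O(\tau^{\nu-\eta}L^2)=o(1)$ if $\nu<\eta$.

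\subsection{}
For the terms with $m=n$ we use the Fourier treatment of sieve weights (compare \cite[Appendix D]{GT}). Write each of $\varrho,V_1,\overline{V_2}$ in the form $\int r(\xi)e^{-(1+i\xi)v}d\xi$ with a Schwartz function $r$. Let $Z_1,Z_2$ be the variables $1+i\xi$ belonging to the two factors $\varrho$, and $X_1,X_2$ those belonging to $V_1,\overline{V_2}$. Put $z_j=Z_j/(\nu L)$, $x_j=X_j/L$ and $c_j(m)=\sum_{al=m}\mu(a)a^{-z_j}l^{-x_j}$.

The diagonal is the integral, against the four Schwartz functions, of
\[
\nu\sum_m\frac{c_1(m)c_2(m)}m=\nu\,\frac{\zeta(1+x_1+x_2)\,\zeta(1+z_1+z_2)}{\zeta(1+x_1+z_2)\,\zeta(1+z_1+x_2)}\,\mathcal A .
\]
Here we used $c_j(p)=p^{-x_j}-p^{-z_j}$. The Euler product $\mathcal A$ is bounded and continuous for $\re x_j,\re z_j\ge0$, and equals $1$ at the origin.

Each zeta factor in the numerator is $O(L)$, and $1/\zeta(1+s)\ll|s|$ for $\re s>0$. So dominated convergence applies as $T\to\infty$, uniformly on $\mathcal V$, and the integrand tends to
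\[
\frac{(Z_2+\nu X_1)(Z_1+\nu X_2)}{(Z_1+Z_2)(X_1+X_2)} .
\]
The integral of this is $\int_0^\infty\varrho'^2\int_0^\infty V_1\overline{V_2}+O(\nu)$, which proves \eqref{3.3}.

If $V$ vanishes beyond $\theta-\nu$, then $(BD_V)^2$ has length at most $P^{2\theta}\le H$. By the mean value theorem for Dirichlet polynomials, $\langle|BD_V|^4\rangle$ is $O(1)$ times its diagonal. The same representation now gives eight zeta factors in the numerator and eight in the denominator. The same bounds show that the diagonal is $O_{\nu,\mathcal V}(1)$. This proves Lemma $\beta$.

\subsection{}
Without the mollifier the diagonal is $O(L)$, and \S5.1 applies with $a=b=1$. By \eqref{3.4}, $\langle Z^2\rangle\ll L$. Covering $[T,T+H]$ by intervals on which such weights are bounded below, we get the first part of the Corollary. The second part follows from the first and Heath-Brown's inequality \cite[Lemma 3]{HB}
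\[
|Z(T)|^2\ll\log T\Big(1+\int_{|v|\le\log^2T}|Z(T+v)|^2e^{-|v|}dv\Big).
\]

\section{Decomposition of the sum $\Sigma$}

\subsection{}
We begin the proof of Lemma $\gamma$, supposing that $\theta<1/3$ and that $\tau$ is large. Fix $h=m-n$, so that $|h|\asymp M/Y$, and fix the class of $n$ modulo $q$. The phase $\tau\log(1+h/n)$ is then a function of a variable of size $M/q$, with derivative of size $\Delta=q\tau/(MY)$. An exponent pair $(k,l)$ bounds the corresponding sum by $O(\Delta^k(M/q)^l+\Delta^{-1})$; see \cite[Chapter 3]{GK}. By partial summation,
\[
\Sigma\ll q^2\big(\tau^kM^{l-k}Y^{-1-k}+M/\tau\big).
\]
The pair $(\frac16,\frac23)$ gives $\Sigma\ll q^2\tau^{-1/500}$ if $M\le\tau^{0.35}$. The pair $(\frac{11}{30},\frac8{15})$ gives the same bound if $Y\ge\tau^{0.332}$. So we may assume that
\begin{equation}\label{6.1}
\tau^{0.35}\le M\le\tau^{0.51},\qquad \tau^{0.001}\le d\le\tau^{1/3-\theta},
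\end{equation}
where $N=\tau^{1/3}$ and $d=N/Y$. From now on we use only that $0\le\alpha<1$, $q(\beta-\alpha)\in\Z$ and $q\le\tau$. We write $\tau^{-\infty}$ for a quantity that is $O(\tau^{-K})$ for every $K$. The letter $C$ in an exponent denotes an absolute constant.

\subsection{}
We recall the Schr\"odinger--Weil representation \cite[Chapters 2 and 4]{Fo}. To a real polynomial $F(x,p)$ of degree at most $2$ corresponds a self-adjoint operator $F^w$ on $L^2(\R)$, obtained by putting $p=(2\pi i)^{-1}d/dx$ and symmetrizing $xp$. The operators $E(F)=\exp(2\pi iF^w)$ generate a Lie group $\widetilde G$, which acts smoothly on the Schwartz space $\mathcal S$. Modulo scalars it is the group $G=SL_2(\R)\ltimes\R^2$ of affine maps of the $(x,p)$-plane. Using the same letter for an operator and its affine map, we have
\begin{equation}\label{6.2}
E(F)\,g=g\,E(F\circ g).
\end{equation}

Put $\Theta_b(\psi)=\sum_{n\in\Z}e(bn)\psi(n)$, $\Theta=\Theta_0$ and $\Theta'=\Theta_{\beta-\alpha}$. Since $E(kx+lp)\psi(x)=e(kx+kl/2)\psi(x+l)$, Poisson summation gives
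\begin{equation}\label{6.3}
|\Theta_b(g\psi)|^2=\sum_{k,l\in\Z}(-1)^{kl}e(bl)\big(E((kx+lp)\circ g)\psi,\psi\big).
\end{equation}

Let $\Gamma\subset G$ consist of the maps with integral translation part and with linear part $\equiv I\pmod{2q}$. By \eqref{6.3}, $|\Theta(\gamma\psi)|=|\Theta(\psi)|$ for $\gamma\in\Gamma$ and all $\psi$. Hence $\gamma$ multiplies the functional $\Theta$ by a constant of modulus one. The same holds for $\Theta'$. The space $\Omega=\Gamma\backslash G$ has Haar volume $O(q^3)$. Integrals over $\Omega$ are taken with respect to the invariant probability measure.

The gradients of the functions $(kx+lp)\circ g$, $k,l\in\Z$, form a unimodular lattice. Let $\cH(g)$ be the sum of $(1+|v|^2)^{-2}$ over its vectors $v$, and let $\ell(g)$ be the length of its shortest non-zero vector. For $\phi$ in a bounded subset of $\mathcal S$,
\begin{equation}\label{6.4}
1\le\cH(g)\ll1+\frac1{\ell(g)},\qquad \int_\Omega\cH\ll1,\qquad |\Theta_b(g\phi)|^2\ll\cH(g).
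\end{equation}
The second estimate follows from Siegel's mean value theorem, and the third from \eqref{6.3}. For $h$ in a compact set we have $\cH(gh)\asymp\cH(g)$, and each derivative of $\cH(gh)$ in $h$ is $O(\cH(g))$.

\subsection{}
Define the flow $u^s=E\big(-s(p-x^2+xp/N)\big)$. Solving $\dot x=1+x/N$, $\dot p=2x-p/N$, we find
\begin{equation}\label{6.5}
\begin{split}
x\circ u^s&=e^{s/N}x+N(e^{s/N}-1),\\
p\circ u^s&=e^{-s/N}p+2N\sinh(s/N)\,x+2N^2(\cosh(s/N)-1).
\end{split}
\end{equation}
For $F=\sum c_{ab}x^ap^b$ put $\|F\|_R=\max_{(a,b)\ne(0,0)}|c_{ab}|R^{a+2b}$. If $1\le R'\le R\le N$ and $|s|\ll R$, then
\begin{equation}\label{6.6}
\|F\circ u^s\|_R\ll\|F\|_R,\qquad \|F\|_{R'}\le\frac{R'}R\|F\|_R .
\end{equation}
Let $m_1=x$, $m_2=p$, $m_3=xp$, $m_4=p^2$, and let $b_k(s)$ be the constant term of $m_k\circ u^s$. In the same range,
\begin{equation}\label{6.7}
b_k(s)=s^k+O(R^{k+1}/N),\qquad b_k'(s)=ks^{k-1}+O(R^k/N).
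\end{equation}

A \emph{$d$-packet} on an interval $K\subset[-10d,10d]$ is a function
\[
\psi=\int_Ku^s\phi_s\,ds ,
\]
where $\phi_s$ is piecewise continuous in $s$ and lies in a bounded set $\mathcal F\subset\mathcal S$. Implied constants may depend on $\mathcal F$. By \eqref{6.4},
\begin{equation}\label{6.8}
|\Theta_b(g\psi)|^2\ll d\,\cM(g),\qquad \cM(g)=\int_{-10d}^{10d}\cH(gu^s)\,ds .
\end{equation}

Let $F(0,0)=0$ and $\|F\|_d\ll d$. Then $E(F)u^s\phi_s=u^sE(F\circ u^s)\phi_s$. The polynomial $F\circ u^s$ is linear in $F$, its constant term is $O(\|F\|_d)$, and its other coefficients are $O(\|F\|_d/d)$. This proves:
\begin{itemize}
\item[(P)] $E(F)\psi$, and each of its derivatives with respect to the five coordinates $c_{ab}d^{a+2b}$, is a $d$-packet, with a larger bounded set $\mathcal F$.
\end{itemize}

\subsection{}
Define $g_0\in\widetilde G$ by
\[
(g_0\psi)(y)=(N/M)^{1/2}e\big(\alpha y+N^2x-\tfrac12Nx^2\big)\psi(x),\qquad x=N(y/M-1).
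\]
Then
\begin{equation}\label{6.9}
x\circ g_0=M\Big(1+\frac xN\Big),\qquad p\circ g_0=\alpha+\frac\tau M\Big(1-\frac xN\Big)+\frac NMp .
\end{equation}
It follows that $(x(p-\alpha)-\tau)\circ g_0=N(p-x^2+xp/N)$. So $a^s=g_0u^sg_0^{-1}$ is a dilation: it maps $e(\alpha y)\phi(y)$ to $e(\alpha y+s\tau/N)e^{-s/2N}\phi(e^{-s/N}y)$. Its linear part is $\operatorname{diag}(e^{s/N},e^{-s/N})$.

For $v\in C_c^\infty(\R)$ define $\psi[v]$ by
\[
(g_0\psi[v])(y)=N^{1/2}y^{-1/2}e\big(\alpha y+\tau\log(y/M)\big)\,v\big(N\log(y/M)\big)
\]
for $y>0$, and by $0$ for $y\le0$. Then $u^s\psi[v]=\psi[v(\cdot-s)]$. Explicitly,
\[
\psi[v](x)=\Big(1+\frac xN\Big)^{-1/2}e\Big(N^3\log\Big(1+\frac xN\Big)-N^2x+\frac{Nx^2}2\Big)v\Big(N\log\Big(1+\frac xN\Big)\Big).
\]
This lies in a bounded subset of $\mathcal S$ when $v$ lies in a bounded set of functions supported in $[-1,1]$. Use a continuous partition of unity at unit scale. It shows that any $v$ with bounded derivatives, supported in an interval inside $[-5d,5d]$, gives a $d$-packet $\psi[v]$ on the $1$-neighbourhood of that interval.

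In $\Sigma$ put $N\log(m/M)=\sigma+yd$ and $N\log(n/M)=\sigma+y'd$. Insert $1=d^{-1}\int k_1(y)\,d\sigma$, where $k_1$ is a smooth probability density on $[-\frac14,\frac14]$. The weight becomes
\[
k_1(y)\,\Psi(\sigma/N+yd/N,\ y-y'),
\]
which is supported in $|\sigma|\le2N$, $|y|\le\frac14$, $\frac34\le|y'|\le\frac{17}4$. Treat the two signs of $y'$ separately. Expand the weight in a Fourier series of period $10$ in $(y,y')$. Multiply by cut-offs that equal $1$ on the support and vanish outside $|y|\le\frac13$ and $\frac23\le\pm y'\le\frac92$.

The coefficients are smooth in $\sigma/N$ and decay rapidly, and the frequencies exceeding $d$ contribute $\tau^{-\infty}$. The other terms involve cut-offs $v$ with uniformly bounded derivatives. Thus $Nd\,\Sigma$ is, up to $\tau^{-\infty}$, a combination with absolutely summable coefficients of integrals
\begin{equation}\label{6.10}
S=\int V(\sigma/N)\,\Theta(g_0u^\sigma\psi)\,\overline{\Theta'(g_0u^\sigma\psi')}\,d\sigma .
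\end{equation}
Here $V$ is smooth with bounded support, $V$ and $V'$ are bounded, and $\psi,\psi'$ are $d$-packets on intervals $K,K'$ at distance at least $d/4$.

\subsection{}
Let $\lambda$ be the infimum of the numbers $\lambda'\ge0$ with the following property: for every constant $C_1$ and every bounded $\mathcal F$,
\begin{equation}\label{6.11}
\int_{|\sigma|\le C_1N}|\Theta(g_0u^\sigma\psi)|^2d\sigma\ll Nd\,\tau^{\lambda'}
\end{equation}
uniformly for all $\alpha$, all $M$ in \eqref{6.1}, all $1\le d\le N^{1/10}$ and all $d$-packets $\psi$. Replacing $\alpha$ by $\beta$ gives the same estimate for $\Theta'$. By \eqref{6.8} and \eqref{7.2} below, $\lambda$ is finite.

Fix a small $\delta>0$, on which implied constants may depend. Put $J=\lceil\tau^\delta\rceil$ and $X=J^5$.

\begin{lemCa}
If $X\le d\le N^{1/10}$ and $J\le\Lambda\le\tau$, then every integral \eqref{6.10} satisfies
\[
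S\ll X^CNd\,\Big\{\Lambda^{-1/2}+\Lambda\,\tau^{5\lambda/12}\Big(\frac{q^3d^{10}}N\Big)^{1/12}\Big\}.
\]
\end{lemCa}

Let $0\le\chi_0\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi(g)=\chi_0(\cM(g)/(\Lambda d))$. Inserting $1-\chi(g_0u^\sigma)$ and $\chi(g_0u^\sigma)$ in \eqref{6.10}, we write
\[
S=S_1+S_2 .
\]

\section{Estimate of $S_1$}

Put $Q=M/N$ and let $|s|\ll N$. By \eqref{6.9}, the lattice belonging to $g_0u^s=a^sg_0$ consists of the vectors
\[
\big(Q_s(k-l\omega_s),\ l/Q_s\big),\qquad Q_s=Qe^{s/N},\quad \omega_s=NQ^{-2}e^{-2s/N}.
\]
Note that $|d\omega_s/ds|\asymp Q^{-2}$. By \eqref{6.1}, $Q\to\infty$ and $Q=o(N)$.

A primitive vector of length less than $1$ corresponds to a reduced fraction $k/l$ with $1\le l\ll Q$ and $|\omega_s-k/l|\ll1/(lQ)$. By \eqref{6.4},
\begin{equation}\label{7.1}
\cH(g_0u^s)\ll1+\sum_{k/l}\frac{Q/l}{1+Q^2|\omega_s-k/l|},
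\end{equation}
where the sum is over these fractions. Each fraction contributes $O((Q/l)\log\tau)$ to the integral over $s$.

Only fractions $k/l\asymp N/Q^2$ occur, and there are $O(lN/Q^2)$ of them with a given $l$. So those with $l\le Q_1$ contribute $O(NQ_1Q^{-1}\log\tau)$ to the integral over $|s|\ll N$. In particular,
\begin{equation}\label{7.2}
\int_{|s|\ll N}\cH(g_0u^s)\,ds\ll N\log\tau .
\end{equation}

Now let $s$ run over an interval of length $20d$. The fractions with $Q_2<l\le2Q_2$ that occur lie in an interval of length $O(d/Q^2+1/(Q_2Q))$, and they are at least $(2Q_2)^{-2}$ apart. So there are $O(1+dQ_2^2/Q^2)$ of them, and they contribute $O((Q/Q_2+d)\log\tau)$.

Take $Q_1=Q/(d\Lambda^{1/2})$. The fractions with $l>Q_1$, together with the term $1$ in \eqref{7.1}, contribute $O(d\Lambda^{1/2}\log^2\tau)=o(\Lambda d)$ to $\cM(g_0u^\sigma)$. Hence, wherever $\cM(g_0u^\sigma)>\Lambda d$, it is $O(1)$ times the contribution of the fractions with $l\le Q_1$. By \eqref{6.8},
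\begin{equation}\label{7.3}
S_1\ll d\cdot d\cdot NQ_1Q^{-1}\log\tau=Nd\,\Lambda^{-1/2}\log\tau .
\end{equation}

\section{Decoupling along the flow}

\subsection{}
Let $n\in\{3,4\}$, $r=n(n+1)/2$ and $\bv(y)=(y,\dots,y^n)$. We use the theorem of Bourgain, Demeter and Guth \cite{BDG}, in the form of \cite[Theorem 1.2]{GLYZ}. Here the frequency of $e(z\cdot\zeta)$ is $\zeta$. If $F_i\in L^{2r}(\R^n)$ has its spectrum within $J^{-n}$ of $\bv([\frac{i-1}J,\frac iJ])$ for $1\le i\le J$, then
\begin{equation}\label{8.1}
\Big\|\sum_iF_i\Big\|_{2r}\ll_\epsilon J^\epsilon\Big(\sum_i\|F_i\|_{2r}^2\Big)^{1/2}.
\end{equation}

Let $I_0$ be an interval of length at most $\tau$, and let $R_0\ge1$. Divide $I_0$ repeatedly into $J$ equal parts until the length is less than $R_0$. Call the final intervals \emph{leaves}. The number of steps is at most $j_0/2$, where $j_0=2\lceil1/\delta\rceil+2$.

For $s\in I_0$ let $f_s$ be a function on $\widetilde G$, and let $1\le w_s^0\le\dots\le w_s^{j_0}$ be functions on $\Omega$. Put
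\[
f_I=\int_If_s\,ds,\qquad W_I^j=\int_Iw_s^j\,ds ,
\]
and assume that each $|f_I|$ is a function on $\Omega$.

\begin{lemCb}
Suppose that for each interval $I=[a,a+R]$ that is divided there is a smooth map $h:[-X,X]^n\to\widetilde G$ such that, for all $s\in I$, all $g$ and $z$, all multi-indices $\bk$ and all $j<j_0$,
\begin{gather}
\partial_z^\bk\Big\{e\Big(-z\cdot\bv\Big(\frac{s-a}R\Big)\Big)f_s(gh(z))\Big\}\ll_\bk X^{-|\bk|}\tau^Cw_s^0(g)^{1/2},\label{8.2}\\
w_s^j(gh(z))\ll w_s^{j+1}(g),\qquad w_s^j(g)\ll w_s^{j+1}(gh(z)).\label{8.3}
\end{gather}
Then
\[
\int_\Omega\frac{|f_{I_0}|^{2r}}{(W_{I_0}^{j_0})^{r-1}}\ll J\sum_{\text{leaves }I}\int_\Omega\frac{|f_I|^{2r}}{(W_I^0)^{r-1}}+\tau^{-\infty}\int_\Omega W_{I_0}^0 .
\]
\end{lemCb}

\begin{proof}
Let $I$ be divided into $I_1,\dots,I_J$. Fix $g$ and a smooth bump $\phi\ge0$ on $[-1,1]^n$, and put $F_i(z)=\phi(z/X)f_{I_i}(gh(z))$. We have $XJ^{-n}\ge J$. So \eqref{8.2} shows that $F_i$ differs from a function with the spectrum required in \eqref{8.1} by at most $\tau^{-\infty}W_I^0(g)^{1/2}$ in $L^{2r}$.

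By H\"older's inequality, $(\sum y_i)^r\le(\sum W_i)^{r-1}\sum y_i^r/W_i^{r-1}$ for $y_i\ge0$ and $W_i>0$. Hence \eqref{8.1} gives
\[
\frac{\|\sum_iF_i\|_{2r}^{2r}}{W_I^{j+1}(g)^{r-1}}\ll J^\epsilon\sum_i\frac{\|F_i\|_{2r}^{2r}}{W_{I_i}^{j+1}(g)^{r-1}}+\tau^{-\infty}W_I^0(g).
\]
By \eqref{8.3} we may move the denominators inside the integrals over $z$, as $W_I^{j+2}(gh(z))$ on the left and $W_{I_i}^j(gh(z))$ on the right. Now integrate over $g\in\Omega$. The measure is invariant under $g\mapsto gh(z)$, so
\[
\int_\Omega\frac{|f_I|^{2r}}{(W_I^{j+2})^{r-1}}\ll J^\epsilon\sum_i\int_\Omega\frac{|f_{I_i}|^{2r}}{(W_{I_i}^j)^{r-1}}+\tau^{-\infty}\int_\Omega W_I^0 .
\]
Take $\epsilon=1/j_0$ and iterate.
\end{proof}

\subsection{}
Our first application is to a single $d$-packet $\psi$, with $X\le d\le N^{1/10}$. Take $n=4$, $I_0=[-10d,10d]$, $R_0=X$, and
\[
f_s(g)=\Theta(gu^s\phi_s),\qquad w_s^j(g)=\cH(gu^s),
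\]
where $\phi_s=0$ outside $K$. For $I=[a,a+R]$ put
\[
h(z)=u^aE(F_z)u^{-a},\qquad F_z=\sum_{k=1}^4z_k\frac{m_k}{R^k}.
\]
Then $h(z)u^s=u^sE(F_z\circ u^{s-a})$. Since $X\le R\le N/X$, \eqref{6.6} and \eqref{6.7} show that
\[
F_z\circ u^{s-a}-z\cdot\bv\big((s-a)/R\big)
\]
is a polynomial whose coefficients are linear in $z$ and are $O(|z|/X)$. So \eqref{8.2} and \eqref{8.3} follow from \eqref{6.4} and the remark after it.

On a leaf, $|f_I|^2\ll XW_I^0$. As $\int_\Omega\cM\ll d$, Lemma~$\gamma_2$ gives
\begin{equation}\label{8.4}
\int_\Omega\frac{|\Theta(g\psi)|^{20}}{\cM(g)^9}\,dg\ll X^{11}d .
\end{equation}
The same holds for $\Theta'$. On the support of $\chi$ we have $\cM\le2\Lambda d$. So, for two $d$-packets, H\"older's inequality gives
\begin{equation}\label{8.5}
\int_\Omega|\Xi|^7\ll X^8\Lambda^7d^7,\qquad\text{where }\ \Xi(g)=\chi(g)\,\Theta(g\psi)\,\overline{\Theta'(g\psi')} .
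\end{equation}

\section{Estimate of $S_2$}

\subsection{}
We have $S_2=\int V(\sigma/N)\,\Xi(g_0u^\sigma)\,d\sigma$. Cut each of $K$ and $K'$ into $X$ equal parts. At the cost of a factor $X^2$ we may then assume that
\begin{equation}\label{9.1}
v-v'=d_0\big(1+O(1/X)\big)\quad(v\in K,\ v'\in K'),\qquad |d_0|\asymp d .
\end{equation}
Use the identity
\[
V(y)=\int_0^1\big\{V(y-y')+(1-y')V'(y-y')\big\}dy'
\]
and cut $[0,N]$ into $X$ equal intervals. It follows that $S_2$ is bounded by $O(X)$ expressions
\begin{equation}\label{9.2}
\frac1N\int_{|\sigma|\ll N}|f_{I_0}(g_0u^\sigma)|\,d\sigma ,
\end{equation}
where $I_0\subset[0,N]$, $|I_0|=N/X$, and $f_s(g)=c(s)\,\Xi(gu^s)$ with $|c(s)|\le1$.

\subsection{}
We apply Lemma $\gamma_2$ to these $f_s$, with $n=3$ and $R_0=Xd$. For $I=[a,a+R]$ put
\[
h(z)=u^aE(F_z)u^{-a},\qquad F_z=\frac1{d_0}\sum_{k=1}^3z_k\frac{m_{k+1}}{(k+1)R^k}.
\]
Thus $\|F_z\|_R\ll|z|R/d$ and $Xd\le R\le N/X$. For $s\in I$ and $|v|\le10d$ we have
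\[
h(z)u^{s+v}=u^{s+v}E(F_z\circ u^{s-a+v}).
\]
By \eqref{6.6}, the non-constant coefficients of $F_z\circ u^{s-a+v}$ are $O(|z|/d)$, hence $O(|z|/X)$.

Write the product of the two theta sums in $\Xi(gh(z)u^s)$ as a double integral over $v\in K$ and $v'\in K'$. The constant terms produce the factor $e(\sum_kz_k\zeta_k)$, where by \eqref{6.7} and \eqref{9.1}
\[
\zeta_k=\frac{b_{k+1}(s-a+v)-b_{k+1}(s-a+v')}{(k+1)d_0R^k}=\Big(\frac{s-a}R\Big)^k+O\Big(\frac1X+\frac dR+\frac RN\Big).
\]
The error is $O(1/X)$. Further, the $\bk$-th derivative of $\chi(gh(z)u^s)$ is $O(X^{-|\bk|})$. This function vanishes for all $z$ unless $\cM(gu^s)\ll\Lambda d$, and in that case \eqref{6.4} bounds the double integral of the absolute values by $O(\Lambda d^2)$. This proves \eqref{8.2}.

By \eqref{6.6}, $\|F_z\circ u^{s-a}\|_d\le C_0X$ for a constant $C_0\ge1$. Let $\mathcal B_j$ be the set of products of at most $j$ operators $E(F)$ with $\|F\|_d\le C_0X$. Put
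\[
w_s^j(g)=1+\sup_{b\in\mathcal B_j}|\Xi(gu^sb)| .
\]
Then \eqref{8.3} holds, and $w_s^0\ll\Lambda d^2$. On a leaf $|f_I|\le W_I^0$, so
\[
\frac{|f_I|^{12}}{(W_I^0)^5}\le|f_I|^7\le(Xd)^6\int_I|\Xi(gu^s)|^7ds .
\]
Write $W=W_{I_0}^{j_0}$. By Lemma $\gamma_2$ and \eqref{8.5},
\begin{equation}\label{9.3}
\int_\Omega\frac{|f_{I_0}|^{12}}{W^5}\ll X^C\Lambda^7Nd^{13}.
\end{equation}

\subsection{}
It remains to pass from the mean over $\Omega$ to the orbit $g_0u^\sigma$. Consider the tube of points
\[
g_{\sigma,z}=g_0u^\sigma E(\widetilde F_z),\qquad \widetilde F_z=\frac Nd\sum_{k=1}^4z_k\frac{m_k}{N^k},\qquad |\sigma|\ll N,\quad|z_k|\le\frac1X .
\]
By \eqref{6.6}, for $s\in I_0$,
\begin{equation}\label{9.4}
g_{\sigma,z}u^s=g_0u^{\sigma+s}E(\widetilde F_z\circ u^s),\qquad \|\widetilde F_z\circ u^s\|_d\ll|z| .
\end{equation}
We need three properties of the tube.

(i) \emph{The tube embeds in $\Omega$.} By \eqref{6.9}, $\widetilde F_z\circ g_0^{-1}$ is a quadratic polynomial in $x/M$ and $M(p-\alpha)/\tau$ with coefficients $O(N)$. By \eqref{6.1}, $N/M$ and $NM/\tau$ are $o(1)$. So $g_0E(\widetilde F_z)g_0^{-1}$ is within $o(1)$ of the identity of $G$.

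Suppose that $\gamma g_{\sigma,z}=g_{\sigma',z'}$ with $\gamma\in\Gamma$. Then $\gamma$ is within $o(1)$ of $a^{\sigma'-\sigma}$. An integral unimodular matrix that close to a bounded positive diagonal matrix is the identity. Hence $\sigma'-\sigma=o(N)$, so $\gamma$ is near the identity, and $\gamma=1$. Now $u^{\sigma'-\sigma}=E(\widetilde F_z)E(-\widetilde F_{z'})$ in $G$, and \eqref{6.5} shows that $\sigma'-\sigma=o(1)$.

The polynomials $p-x^2+xp/N,m_1,\dots,m_4$ form a basis of the Lie algebra of $G$, uniformly in $N$. So $\sigma$ and the four coefficients of $\widetilde F_z$ are local coordinates with Haar density $\asymp1$. It follows that $(\sigma,z)=(\sigma',z')$. It also follows that the tube has Haar volume $\asymp X^{-4}d^{-4}N^{-5}$. Thus, for a function $F\ge0$ on $\Omega$,
\begin{equation}\label{9.5}
\operatorname*{mean}_{\sigma,z}F(g_{\sigma,z})\ll q^3X^4d^4N^5\int_\Omega F .
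\end{equation}

(ii) \emph{The weight $W$ is not large on the tube.} The Poisson bracket satisfies $\|\{F,F'\}\|_d\ll d^{-3}\|F\|_d\|F'\|_d$, and $X\le d$. By the Campbell--Hausdorff formula, every element of $\mathcal B_{j_0+1}$ is a scalar multiple of some $E(F)$ with $\|F\|_d\ll X$. So \eqref{9.4} gives
\[
w_s^{j_0}(g_{\sigma,z})\le1+\sup_{\|F\|_d\ll X}\Big(|\Theta(g_0u^{\sigma+s}E(F)\psi)|^2+|\Theta'(g_0u^{\sigma+s}E(F)\psi')|^2\Big).
\]
By Sobolev's inequality, the supremum is bounded by the integrals of the squared derivatives of order at most $3$ over a five-dimensional box of side $O(X)$. By (P), these derivatives are theta sums of $d$-packets that do not depend on $s$. Integrating over $s$ and using \eqref{6.11}, we get
\begin{equation}\label{9.6}
W(g_{\sigma,z})\ll X^6Nd\,\tau^\lambda .
\end{equation}

(iii) \emph{The function $f_{I_0}$ varies slowly across the tube.} The constant term of $\widetilde F_z\circ u^s$ cancels in $\Xi$. By \eqref{9.4}, (P) and \eqref{6.8}, every derivative of $f_{I_0}(g_{\sigma,z})$ in $z$ is $O(\tau^C)$; the factor $\chi$ is handled as in \S9.2. So on the cube $|z_k|\le1/X$ this function is a polynomial of bounded degree, up to any prescribed negative power of $\tau$. All norms on such polynomials are equivalent, and therefore
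\begin{equation}\label{9.7}
|f_{I_0}(g_0u^\sigma)|\ll\operatorname*{mean}_z|f_{I_0}(g_{\sigma,z})|+\tau^{-1}.
\end{equation}

\subsection{}
By \eqref{9.3}, \eqref{9.5} and \eqref{9.6},
\begin{align*}
\operatorname*{mean}_{\sigma,z}|f_{I_0}(g_{\sigma,z})|^{12}
&\ll X^C\,(Nd\,\tau^\lambda)^5\cdot q^3d^4N^5\cdot\Lambda^7Nd^{13}\\
&=X^C(Nd)^{12}\Lambda^7\tau^{5\lambda}\,\frac{q^3d^{10}}N .
\end{align*}
With \eqref{9.2}, \eqref{9.7} and H\"older's inequality this gives
\[
S_2\ll X^CNd\,\Lambda\,\tau^{5\lambda/12}\Big(\frac{q^3d^{10}}N\Big)^{1/12}.
\]
Together with \eqref{7.3}, this proves Lemma $\gamma_1$.

\section{Estimates of $\lambda$ and $\Sigma$}

\subsection{}
We show that $\lambda=0$. Majorize the range of integration in \eqref{6.11} by a smooth $V(\sigma/N)$. Write $|\Theta(g_0u^\sigma\psi)|^2$ as a double integral over $(s,s')\in[-10d,10d]^2$.

Bisect $[-10d,10d]$ repeatedly. Take the squares $K\times K'$ for which $K$ and $K'$ belong to the same generation and do not touch, while their parents touch or coincide. Those of side at least $5X$ tile the big square, apart from a set on which $|s-s'|\ll X$. By \eqref{6.4} and \eqref{7.2}, that set contributes $O(XNd\log\tau)$.

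There are $O(d/d')$ squares of side $5d'$, where $X\le d'\le d$. After a translation of $\sigma$ by $O(d)$, each gives an integral \eqref{6.10} with $d'$ in place of $d$, with $\Theta'=\Theta$ and with $q=1$. By Lemma~$\gamma_1$ with $\Lambda=J$, it is $O(X^CNd'\tau^{5\lambda/12})$.

Summing over the $O(\log\tau)$ generations, we see that the left side of \eqref{6.11} is $O(X^CNd\,\tau^{5\lambda/12})$. Hence
\[
\lambda\le\tfrac5{12}\lambda+5C\delta .
\]
Since $\lambda$ is finite and $\delta$ is arbitrary, $\lambda=0$.

\subsection{}
Put $\epsilon_0=10\theta-3>0$. By \eqref{6.1}, $d^{10}/N\le\tau^{-\epsilon_0}$. Let $q\le\tau^{\epsilon_0/12}$ and take $\Lambda=\tau^{\epsilon_0/24}$. For small $\delta$, Lemma~$\gamma_1$ and the decomposition of \S6.4 give
\[
\Sigma\ll X^C\tau^{-\epsilon_0/48}\ll\tau^{-\epsilon_0/50}.
\]
Together with \S6.1, this proves Lemma $\gamma$ with $\eta=\min(\epsilon_0/50,\,1/1500)$. The proofs of the Theorem and of the Corollary are complete.

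\begin{thebibliography}{99}

\bibitem{AF} L. Alp\"oge, R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.

\bibitem{BI} E. Bombieri, H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa (4) 13 (1986), 449--472.

\bibitem{Bo} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. 30 (2017), 205--224.

\bibitem{BDG} J. Bourgain, C. Demeter, L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. 184 (2016), 633--682.

\bibitem{BW} J. Bourgain, N. Watt, \emph{Decoupling for perturbed cones and the mean square of $|\zeta(\frac12+it)|$}, Int. Math. Res. Not. (2018); arXiv:1505.04161.

\bibitem{CGZZ} X. Cen, X. Gao, C. Zhang, J. Zhang, \emph{A new bound for the Gauss circle problem}, arXiv:2610.21730.

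\bibitem{Fo} G. B. Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

\bibitem{GK} S. W. Graham, G. Kolesnik, \emph{Van der Corput's method of exponential sums}, Cambridge University Press, 1991.

\bibitem{GT} B. Green, T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010), 1753--1850.

\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung, P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021), 1983--1998.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020), 779--830.

\bibitem{Ha} R. R. Hall, \emph{A Wirtinger type inequality and the spacing of the zeros of the Riemann zeta-function}, J. Number Theory 93 (2002), 235--245.

\bibitem{HL} G. H. Hardy, J. E. Littlewood, \emph{The zeros of Riemann's zeta-function on the critical line}, Math. Z. 10 (1921), 283--317.

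\bibitem{HB} D. R. Heath-Brown, \emph{The twelfth power moment of the Riemann-function}, Quart. J. Math. 29 (1978), 443--462.

\bibitem{Ka} A. A. Karatsuba, \emph{On the zeros of the function $\zeta(s)$ on short intervals of the critical line}, Math. USSR-Izv. 24 (1985), 523--537.

\bibitem{La} Y. Lamzouri, \emph{A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line}, arXiv:2609.02882.

\bibitem{Ma} J. Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms}, Ann. of Math. 158 (2003), 419--471.

\bibitem{Mo} J. Moser, \emph{Improvement of the theorem of Hardy--Littlewood on density of zeros of the function $\zeta(\frac12+it)$}, English version, arXiv, September 2014.

\bibitem{RKA} Z. Kh. Rakhmonov, Sh. A. Khayrulloev, A. S. Aminov, \emph{Zeros of the Davenport--Heilbronn function in short intervals of the critical line}, Chebyshevskii Sb. 20 (2019), no.~4, 306--329.

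\bibitem{Se} A. Selberg, \emph{On the zeros of Riemann's zeta-function}, Skr. Norske Vid.-Akad. Oslo I (1942), no.~10.

\bibitem{St} J. Steuding, \emph{On simple zeros of the Riemann zeta-function in short intervals on the critical line}, Acta Math. Hungar. 96 (2002), 259--308.

\bibitem{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford University Press, 1986.

\bibitem{BWa} B. Wang, \emph{Simple critical zeros and distinct zeros of the Riemann zeta function in short intervals}, arXiv:2609.07918.

\bibitem{XWa} X. Wang, \emph{Small cap decoupling, exponential sums and lattice points}, arXiv:2611.41762.

\end{thebibliography}

\end{document}
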